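\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\tmix}{\tau_{\rm mix}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\He}{He}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The uniform mixing time of the Thorp shuffle\\ for every even deck size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
In a Thorp shuffle the two halves of a deck of $n$ cards are interleaved, and
a fair coin sets the order within each of the $n/2$ pairs. We show that for
every even $n$, after $O(\log n)$ shuffles each of the $n!$ arrangements has
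probability $(1+o(1))/n!$. This order is optimal. For $n=2^d$ we also show
that $(3-o(1))d$ shuffles are needed for this, whereas counting gives only
$2d-O(1)$.
\end{abstract}

\section{Introduction}
\subsection{The Thorp shuffle}
When is every arrangement of a shuffled deck about as likely as every other?
Work on card shuffling, such as the analysis of the riffle shuffle by Bayer and
Diaconis \cite{bd}, is mostly phrased in total variation distance, which
overlooks a small set of exceptional arrangements. Here we allow no exceptions.

The shuffle we study is due to Thorp \cite{th}. Let $n$ be even and number the
positions $0,\dots,n-1$. For $0\le x<n/2$, call the pair $\{x,x+n/2\}$ a
\emph{switch}.

\smallskip\noindent{\bf Definition: Thorp shuffle.} In one step, the two cards
in each switch $\{x,x+n/2\}$ move to positions $2x$ and $2x+1$. Their order is
decided by a fair coin, independently for each switch and each step.
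\smallskip

For $n=2^d$, Morris \cite{m44} proved that the uniform mixing time is
$O(d^{44})$, and Montenegro and Tetali \cite{mt} lowered the exponent to $29$.
In total variation, Morris later obtained $O(\log^4n)$ for all even $n$
\cite{m4} and $O(d^3)$ for $n=2^d$ \cite{m3}. In 2026, again for $n=2^d$, Jiang
\cite{jiang} obtained $O(d^{5/3})$ and a series of preprints by OpenAI reached
the optimal order $d$, both in total variation \cite{o1} and in $L^2$
\cite{o3}. By Cauchy--Schwarz, the $L^2$ result gives uniform mixing in $O(d)$
steps.

These optimal bounds rely on the fact that $2^d$ positions form a hypercube, on
which the shuffle splits into independent smaller shuffles. For general even
$n$ this structure is absent, and \cite{o1} leaves that case aside. We know of
no polylogarithmic bound in the literature on the uniform mixing time for
general even $n$. We prove a bound of the optimal order.

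\subsection{Statement of main result}
Name each card by its initial position, and let $\pi_t(x)$ be the position of
card $x$ after $t$ steps. As in \cite{m44}, the \emph{(uniform) mixing time} is
\[
\tmix=\min\Bigl\{t:\ \bigl|n!\,\P(\pi_t=g)-1\bigr|\le\tfrac14
\text{ for all }g\in\Sym_n\Bigr\}.
\]

\begin{theorem}\label{main}
There are universal constants $C,c>0$ such that for every even $n$ and every
$t\ge C\log n$,
\[
\max_{g\in\Sym_n}\bigl|n!\,\P(\pi_t=g)-1\bigr|\le2^{-ct}.
\]
In particular, $\tmix=\Theta(\log n)$.
\end{theorem}

Logarithms are to base $2$. The lower bound in Theorem \ref{main} comes from
counting: full support requires $2^{tn/2}\ge n!$, so $\tmix\ge2\log(n/e)$. For
uniform mixing, counting does not give the right constant.

\begin{theorem}\label{lower}
If $n=2^d$ with $d\ge4$, then $\tmix\ge3d-\lceil\log d\rceil-1$.
\end{theorem}

We do not determine the leading constant. We expect $\tmix=(3+o(1))d$ for
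$n=2^d$, but the constant in our upper bound is far larger.

We prove Theorem \ref{main} by showing that $O(\log n)$ steps contract every
nontrivial irreducible representation of $\Sym_n$ by a power of its dimension.
A total variation argument may discard a bad event of probability $o(1)$. Here
we can discard only events whose probability is a negative power of the
dimension, which may be as small as $n^{-cn}$. We therefore let the coins have
an \emph{arbitrary} joint law. Our main technical result, Lemma \ref{key}, says
that if the coins lack $D$ bits of entropy, then the final positions of a
random two thirds of the cards lack only $O(D)$ bits, up to a small error. It
is essential that the constant in $O(D)$ does not grow with $n$.

Section \ref{prelim} collects background. Section \ref{transfer} turns entropy
bounds into bounds on Fourier coefficients. Section \ref{tagged} introduces the
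tagged card and analyzes one of its steps, and Section \ref{sparse} treats the
representations that involve few cards. In Section \ref{fourier} we state Lemma
\ref{key} and use it to bound all the Fourier coefficients. The theorems are
proved in Section \ref{proofs}, and Lemma \ref{key} in the two appendices.

\section{Paths, entropy and representations}\label{prelim}
Put $d=\lfloor\log n\rfloor$ and $r=\lceil d^{1/4}\rceil$. Except in Section
\ref{proofs}, we assume that $n$ is large. The letters $C,c$ denote positive
universal constants, and $\eta$ denotes a quantity at most $2^{-cr}$. All three
may change from line to line. Note that $d^C\eta$ is again of the form $\eta$.

\smallskip\noindent{\bf Paths.} A card moves by the rule
$X_i=2X_{i-1}+u_i\bmod n$ with $u_i\in\{0,1\}$. The two cards in a switch
receive opposite bits. Thus $X_i=2^iX_0+U\bmod n$, where $U<2^i$ has binary
digits $u_1,\dots,u_i$. This has two consequences.
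\begin{enumerate}
\item[(P1)] For $i\le d$, at most one path of $i$ steps joins two given positions.
\item[(P2)] Two cards share a switch at most once in any $d$ consecutive steps.
\end{enumerate}
Indeed, if (P2) failed, following one card or the other between the two
meetings would contradict (P1).

\smallskip\noindent{\bf Entropy.} We write $H$, $I$ and $D(\cdot\|\cdot)$ for
entropy, mutual information and relative entropy. We freely use their chain
rules and the inequalities of Pinsker and Fano \cite{ct}. Let
$\He(p,q)=\sum_x(\sqrt{p(x)}-\sqrt{q(x)})^2$. This is jointly convex, it is at
most $\min(2,D(p\|q))$, and its square root is a metric. Moreover,
\begin{align}
\E_pY&\le2\E_qY+4\He(p,q)&&\text{if }0\le Y\le2,\label{change}\\
D(p\|q)&\le C(1+\log M)\He(p,q)&&\text{if }p\le Mq.\label{reverse}
\end{align}
These follow from $p\le2q+2(\sqrt p-\sqrt q)^2$ and from
$y\ln y-y+1\le C(1+\log M)(\sqrt y-1)^2$ on $[0,M]$.

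Suppose that $Y$ takes values in a set of size $M$. Its \emph{deficit} on an
event $G$, given a $\sigma$-field $\cF$, is
\[
\df_G(Y\mid\cF)=\E\bigl[\one_G\log\bigl(M\,\P(Y\mid\cF,G)\bigr)\bigr].
\]
Here $\P(Y\mid\cdots)$ is the conditional probability of the value that $Y$
actually takes. Equivalently, the deficit is $\P(G)(\log M-H(Y\mid\cF))$, with
the entropy computed under $\P(\cdot\mid G)$. We omit $G$ when it is the whole
space. Deficits are nonnegative and obey the chain rule. Enlarging $\cF$ to
$\cF'$ raises the deficit by an amount between $0$ and
$I(Y;\cF'\mid\cF,\one_G)$. In particular,
\begin{equation}\label{shrink}
\df_{G'}(Y\mid\cF)\le\df_G(Y\mid\cF)+H(\one_{G\setminus G'})
\qquad\text{if }G'\subset G.
\end{equation}

\smallskip\noindent{\bf Representations.} See \cite{sagan} for the standard
facts used below. For a partition $\lambda$, let $\rho_\lambda$ be the
corresponding irreducible unitary representation and $\Delta_\lambda$ its
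dimension. For $\lambda\vdash n$, put $K_\lambda=\E\rho_\lambda(\pi_1)$, so that
$K_\lambda^t=\E\rho_\lambda(\pi_t)$. The \emph{level} of $\lambda$ is
$n-\lambda_1$. All matrix norms are operator norms.

\begin{lemma}\label{shapes}
If $\lambda$ has more than $n/2$ rows, then $K_\lambda=0$. Otherwise
$\Delta_\lambda\ge2^{k/3}$, where $k$ is the level.
\end{lemma}
\begin{proof}
One step averages over a Young subgroup $\Sym_2^{n/2}$ and then applies a fixed
permutation. By Young's rule, this subgroup fixes no nonzero vector if
$\lambda$ has more than $n/2$ rows.

Otherwise, fill the antidiagonals of the diagram one after another, each in any
order. This gives at least $2^{n-a}$ standard tableaux, where $a$ is the number
of nonempty antidiagonals. A cell $(i,j)$ with $i,j\ge2$ satisfies
$i+j-1\le ij/2+1\le n/2+1$. So $a\le\max(n-k,n/2+1)$, and $n-a\ge k/3$.
\end{proof}

\section{From entropy bounds to Fourier bounds}\label{transfer}
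The next lemma is an entropy version of the transfer from partial permutations
to Fourier coefficients in \cite{o1,o2}. The use of complementary blocks comes
from there. Call $h$ \emph{admissible} for $N$ if
$N-h\in\{\lfloor N/3\rfloor,\lceil N/3\rceil\}$.

\begin{lemma}\label{coset}
Let $\Pi$ be a random element of $\Sym_N$, where $N\ge3$, and let $L\ge1$ and
$M\ge0$. Suppose that for every event $A$ of positive probability and every
admissible $h$, the entropy of $\Pi|_T$ under $\P(\cdot\mid A)$, averaged over
the $h$-sets $T$, is at least
\[
\log\frac{N!}{(N-h)!}-L\log\frac1{\P(A)}-M.
\]
Then for every $\mu\vdash N$, the norm $a=\|\E\rho_\mu(\Pi)\|$ satisfies
\[
15L\log(2/a)\ge\log\Delta_\mu-9M-C\sqrt N.
\]
\end{lemma}
\begin{proof}
Assume that $a>0$, and write $\rho=\rho_\mu$ and $\Delta=\Delta_\mu$. Choose unit
vectors $v,w$ with $\E\langle w,\rho(\Pi)v\rangle=a$. The event
$A=\{|\langle w,\rho(\Pi)v\rangle|\ge a/2\}$ has probability at least $a/2$.

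Partition the $N$ points into blocks $B_1,B_2,B_3$ whose sizes differ by at
most one. Each irreducible constituent of $\rho$ under
$\Sym_{B_1}\times\Sym_{B_2}\times\Sym_{B_3}$ is a tensor product of three
factors, and one of them has dimension at most $\Delta^{1/3}$. So there is an
orthogonal decomposition $v=v_1+v_2+v_3$ in which $v_i$ lies in a sum of
irreducible $\Sym_{B_i}$-modules of dimension at most $\Delta^{1/3}$.

Let $\phi_i(g)=\langle w,\rho(g)v_i\rangle$. By Schur orthogonality, its mean
square over $\Sym_N$ is at most $1/\Delta$. On a coset $g\Sym_{B_i}$, it is a
combination of matrix coefficients of representations of $\Sym_{B_i}$ of
dimension at most $\Delta^{1/3}$. There are at most $2^{C\sqrt N}$ of these. By
Fourier inversion and Cauchy--Schwarz, the maximum of $|\phi_i|^2$ on the coset
is at most $2^{C\sqrt N}\Delta^{2/3}$ times its mean there. Call a coset
\emph{large} if $|\phi_i|\ge a/6$ somewhere on it. By Markov's inequality, the
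fraction of cosets that are large is at most
\[
\theta=36\cdot2^{C\sqrt N}\Delta^{-1/3}a^{-2}.
\]

The coset $\Pi\Sym_{B_i}$ records exactly the restriction of $\Pi$ to the
complement of $B_i$. Let $p_i$ be the probability, given $A$, that this coset
is large. Then its entropy given $A$ is at least $p_i\log(1/\theta)-1$ below the
maximum. Also $p_1+p_2+p_3\ge1$. Summing over $i$ and averaging over the
partition gives
\[
\log(1/\theta)-3\le3L\log(2/a)+3M.
\]
(This is trivial if $\theta\ge1$.) Substituting for $\theta$ proves the lemma.
\end{proof}

\section{The tagged card}\label{tagged}
We shall follow one card given the paths of some others. Such conditional laws
underlie the chameleon process of \cite{m44} and the card-by-card arguments of
\cite{mrs,hmr,o1}. The difference here is that the coins need not be fair or
independent.

Put $m=\lfloor d/r\rfloor$ and $t_0=200mr$. In this section and in the
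appendices, the coins of the first $t_0$ steps have an arbitrary law $\nu$,
whose relative entropy with respect to the fair law is $D$. Write
$D=\sum_iD_i$, where $D_i$ is the mean relative entropy of the coins of step
$i$ given all earlier coins.

Fix a set $S$ of $N\ge11$ cards and an integer $0\le k\le0.7(N-1)$. Order $S$
uniformly at random, independently of the coins. The first $k$ cards are
\emph{exposed} and the next is \emph{tagged}. Let $X_i$ and $u_i$ be the
positions and bits of the tagged card. Let $\zeta$ be an independent uniform
point of $[0,1)$, to be used in Appendix A. Let $\cE_i$ be generated by $\zeta$,
the list of exposed cards, and their paths up to time $i$. Put
\[
\cG_i=\cE_i\vee\sigma(X_0),\qquad \cH_i=\cE_i\vee\sigma(X_0,\dots,X_i).
\]
Given the coins and the exposed cards, the tagged card is uniform among the
remaining $N-k\ge0.3N$ cards of $S$. Hence $X_0$ and $X_i$ are each equal to any
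given point with probability at most $1/(N-k)$ given $\cE_i$, and the law of
$X_0$ given $\cE_i$ does not depend on $i$.

Let $\xi_i$ be the coins of step $i$ at the switches that hold an exposed card.
Step $i$ is \emph{forced} if the tagged card is in one of these switches, and
\emph{free} otherwise. Let $q_i$ be the point mass at the bit that $\xi_i$
dictates for $u_i$ if the step is forced, and the uniform law on $\{0,1\}$ if it
is free. Define
\[
\Lambda_i=\log\frac{\P(\xi_i,u_i\mid\cH_{i-1})}{\P(\xi_i\mid\cE_{i-1})\,q_i(u_i)},
\qquad\sigma_i=\E\Lambda_i,\qquad\kappa_i=\sigma_i+\frac{D_i}N,\qquad
\kappa=\sum_{i\le t_0}\kappa_i.
\]
Let $\tilde\P_i$ be the law that agrees with $\P$ on $\cH_{i-1}$, then draws
$\xi_i$ from $\P(\cdot\mid\cE_{i-1})$, and then draws $u_i$ from $q_i$. Thus
$\sigma_i$ is the relative entropy of $\P$ with respect to $\tilde\P_i$ on
$\cH_i$. We record four properties.

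First, let $A_i(k)$ be the mean relative entropy of $\xi_i$ given $\cE_{i-1}$
with respect to fair coins. By convexity, $0\le A_i(k)\le D_i$. Since
$\sigma_i=A_i(k+1)-A_i(k)$, summing over $k$ gives
\begin{equation}\label{budget}
\sum_k\kappa\le2D.
\end{equation}
Second, $I(\cH_{i-1};\xi_i\mid\cE_{i-1})\le\sigma_i$. So for
$\cH_{i-1}$-measurable $Y$ and $Z$,
\begin{equation}\label{leak}
I(Y;\cG_i\mid\cG_{i-1},Z)\le\sigma_i.
\end{equation}
Third, Bayes' rule gives
\begin{equation}\label{bayes}
\P(X_0,\dots,X_i\mid\cG_i)
=\P(X_0,\dots,X_{i-1}\mid\cG_{i-1})\,q_i(u_i)\,2^{\Lambda_i}.
\end{equation}
Fourth, if $Y$ is the sum of the $\Lambda_i$ over an interval of steps, then
\begin{equation}\label{tail}
\P(Y>y)\le2\,\E Y/y\qquad(y\ge3).
\end{equation}
To see this, note that $\E2^{-Y}\le1$. So the nonnegative variable
$Y-(1-2^{-Y})/\ln2$ has mean at most $\E Y$, and it exceeds $y/2$ when $Y>y$.

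The next lemma says that the bit $u_i$ is nearly fair as long as the position
of the tagged card is hard to guess.

\begin{lemma}\label{onestep}
Let $G\in\cH_{i-1}$, and let $Z$ be $\cH_{i-1}$-measurable with at most $M$
values. Let $F$ be an event such that
$\P(G\cap F,\,X_{i-1}=x\mid\cG_{i-1})\le\theta$ for all $x$. Then
\[
\df_G(u_i\mid\cG_i,Z)\le C\bigl(\kappa_i+\P(G\setminus F)+M\theta\bigr).
\]
\end{lemma}
\begin{proof}
Let $p$ be the law of $X_{i-1}$ given $\cG_{i-1}$, $Z$ and $G$, viewed as a
column vector. Put $\Sigma=\E[\one_G\,pp^{\sf T}\mid\cE_{i-1}]$. This matrix is
positive semidefinite with nonnegative entries. Its row sums are
$\P(G,X_{i-1}=x\mid\cE_{i-1})\le1/(N-k)$, so $\|\Sigma\|\le1/(N-k)$. Splitting on
$F$ and summing over the values of $Z$ gives
\[
\E\tr\Sigma=\E[\one_G\,p(X_{i-1})]\le\P(G\setminus F)+M\theta.
\]

Suppose that at time $i-1$ position $x$ holds no exposed card but the other
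position of its switch does. Then $\xi_i$ dictates a bit $u$ for the card at
$x$, and we put $e_x=(-1)^u$. Put $e_x=0$ for all other $x$. On $G$, the
conditional mean of $(-1)^{u_i}$ given $(\cG_i,Z,\one_G)$ under $\tilde\P_i$ is
$w=\sum_xp(x)e_x$. Moreover $\tilde\E_i[\one_Gw^2]=\E[e^{\sf T}\Sigma e]$.

Let $\alpha=(N-k)/4$ and condition on $\cE_{i-1}$. If $\xi_i$ were fair, the
nonzero $e_x$ would be independent signs. With $g$ a standard Gaussian vector,
we would then have
\[
\E\exp(\alpha e^{\sf T}\Sigma e)
=\E\exp\bigl(\sqrt{2\alpha}\,e^{\sf T}\Sigma^{1/2}g\bigr)
\le\E\exp(\alpha g^{\sf T}\Sigma g)
=\det(1-2\alpha\Sigma)^{-1/2}\le\exp(2\alpha\tr\Sigma),
\]
because $\alpha\|\Sigma\|\le1/4$. The variational formula for relative entropy
therefore gives, for the actual law of $\xi_i$,
\[
\tilde\E_i[\one_Gw^2]\le2\,\E\tr\Sigma+A_i(k)/\alpha\le2\,\E\tr\Sigma+CD_i/N.
\]
By (\ref{change}), $\E[\one_Gw^2]\le2\tilde\E_i[\one_Gw^2]+4\sigma_i$. Let $w'$ be
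the corresponding conditional mean under $\P$. The chain rule and Pinsker's
inequality give $\E[\one_G(w-w')^2]\le2\sigma_i$. Finally, a random sign with
mean $w'$ has entropy at least $1-w'^2$, so the deficit is at most
$\E[\one_Gw'^2]$.
\end{proof}

\section{A few cards rarely meet}\label{sparse}
In this section the coins are fair. The proof below combines two known devices:
the cancellation of isolated paths, as in \cite{o3}, and negative correlation
after $d$ preliminary steps, as in \cite{jiang}.

\begin{lemma}\label{few}
If $\lambda$ has level $k\ge1$, then $\|K_\lambda^{3d+2}\|\le(Cdk/n)^{k/8}$.
\end{lemma}
\begin{proof}
Put $s=2d+2$. We may assume that $sk\le n$. The representation $\rho_\lambda$
occurs in the functions on ordered $k$-tuples of distinct positions, but not in
those on $(k-1)$-tuples. Extending by zero, we realize it in functions $f$ on
$\mathbb Z_n^k$ that are supported on distinct tuples and sum to zero in each
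coordinate. Let $\mathsf R_t(x,y)=\one\{\pi_t(x)=y\}$ and
$M_t=\E\mathsf R_t^{\otimes k}$. We must bound $M_dM_sf$, which is again supported
on distinct tuples.

Let $Q=\E\mathsf R_s$, and let $J$ be the matrix with all entries $1/n$. Every
entry of $Q-J$ is at most $2^{-s}$ in absolute value, so $\|Q-J\|\le1/n$. Expand
\[
M_s=\sum_{T\subset\{1,\dots,k\}}C_T\otimes Q^{\otimes T^c},
\qquad C_T=\E(\mathsf R_s-Q)^{\otimes T}.
\]
When a term acts on $f$, each factor $Q$ in $Q^{\otimes T^c}$ may be replaced by
$Q-J$. So a term with $|T|\le k/2$ contributes at most $2^kn^{-k/2}\|f\|$.

Now let $j=|T|>k/2$, and put $\psi(x)=\sum_y|C_T(x,y)|$, a symmetric function
on $\mathbb Z_n^j$. Expanding $C_T$ gives an alternating sum, over
$T'\subset T$, of transition kernels. In the kernel for $T'$, the walkers in
$T'$ follow one common shuffle and the others follow independent shuffles.
Consider a family of paths in which some path never shares a switch with the
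others. Its probability does not depend on whether that walker belongs to $T'$,
so its contributions cancel. Hence the average of $\psi$ is at most the sum over
$T'$ of the probability that no walker is isolated, when the starting points
are independent and uniform.

Given the shuffles, these walkers are independent, and each is uniform at every
time. So a walker meets a given path with probability at most $2s/n$. A graph on
$j$ vertices with no isolated vertex has a dominating set of size at most $j/2$.
A union bound over that set gives
\[
n^{-j}\sum_x\psi(x)\le4^j(sj/n)^{j/2}.
\]

Next, for a set $S$ of $j$ cards and any set $V$ of positions,
\[
\P(V\subset\pi_t(S))\le\prod_{y\in V}\P(y\in\pi_t(S)).
\]
This follows by induction on $t$. A switch whose inputs have occupation
probabilities $p,p'$ contributes $(p+p')/2$ if one of its outputs is in $V$, and
$pp'\le((p+p')/2)^2$ if both are. At $t=d$ each factor is at most $2j/n$, by
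(P1). So for every distinct $j$-tuple $x$,
\[
\E\psi(\pi_d(x))\le\frac{(2j/n)^j}{j!}\sum_y\psi(y)\le(8e)^j(sj/n)^{j/2}.
\]
This bounds the absolute row sums of $M_d(C_T\otimes Q^{\otimes T^c})$ in the
rows indexed by distinct tuples. The absolute column sums are at most $2^j$. By
Schur's test, the term contributes at most $C^k(sk/n)^{k/8}\|f\|$ on those
rows. Summing over $T$ completes the proof.
\end{proof}

\section{A bound on the Fourier coefficients}\label{fourier}
The following is our main technical result. Its proof occupies Appendices A
and B.

\begin{lemma}\label{key}
Let the coins of the first $t_0$ steps have any law $\nu$, with relative entropy
$D$ with respect to the fair law. Let $S$ be a set of $N\ge11$ cards and let $h$
be admissible for $N$. Then the average of $H(\pi_{t_0}|_T)$ over the $h$-sets
$T\subset S$ is at least
\begin{equation}\label{keya}
h(\log n-Cr)-CD.
\end{equation}
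If $S$ is the whole deck, the average is also at least
\begin{equation}\label{keyb}
\log\frac{n!}{(n-h)!}-CD-n2^{-c_0r},
\end{equation}
where $c_0>0$ is universal.
\end{lemma}

We apply this to the fair law conditioned on an event $A$, for which
$D=\log(1/\P(A))$.

\begin{lemma}\label{contract}
There is a time $t_1\le Cd$ such that $\|K_\lambda^{t_1}\|\le1/\Delta_\lambda$
for every $\lambda\vdash n$.
\end{lemma}
\begin{proof}
Since $\|K_\lambda\|\le1$, it is enough to find such a time for each $\lambda$
separately. By Lemma \ref{shapes}, we may assume that $\lambda$ has at most
$n/2$ rows and level $k\ge1$. Put $\varepsilon=2^{-c_0r/2}$.

\smallskip\noindent{\bf Case 1: $k\ge\varepsilon n$.} Here
$\log\Delta_\lambda\ge\varepsilon n/3$. By (\ref{keyb}), Lemma \ref{coset} applies
to $\pi_{t_0}$ with $L=C$ and $M=\varepsilon^2n$. Both $M$ and $\sqrt n$ are
$o(\varepsilon n)$, so $\|K_\lambda^{t_0}\|\le\Delta_\lambda^{-c}$. A bounded
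multiple of $t_0$ therefore works.

\smallskip\noindent{\bf Case 2: $k<\varepsilon n$.} Let $\mu\vdash k$ be $\lambda$
with its first row removed. We claim that
\begin{equation}\label{deep}
\|K_\lambda^{t_0}\|\le\binom nk2^{Crk}\Delta_\mu^{-c}.
\end{equation}
This is trivial for $k\le10$, so let $k\ge11$. By Pieri's rule, $\rho_\lambda$
occurs in the representation induced from $\rho_\mu\otimes1$ on
$\Sym_k\times\Sym_{n-k}$. In that representation, the mean of $\pi_{t_0}$ is a
block matrix indexed by pairs $S,S'$ of $k$-sets. The block for $S,S'$ is
\[
q\;\E[\rho_\mu(\Pi)\mid\pi_{t_0}(S)=S'],\qquad q=\P(\pi_{t_0}(S)=S'),
\]
where $\Pi\in\Sym_k$ is the induced bijection from $S$ to $S'$, each listed in
increasing order. Suppose that $q>0$, and let $a$ be the norm of the conditional
expectation. By (\ref{keya}), Lemma \ref{coset} applies to $\Pi$ under the
conditional law, with $L=C$ and $M=Crk+C\log(1/q)$. It gives
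\[
C\log\frac2{qa}\ge\log\Delta_\mu-Crk.
\]
So every block has norm at most $2^{Crk}\Delta_\mu^{-c}$, which proves
(\ref{deep}).

Since $n/k\ge2^{c_0r/2}$, inequality (\ref{deep}) and Lemma \ref{few} give
\[
\|K_\lambda^{t_0}\|\le(n/k)^{Ck}\Delta_\mu^{-c},\qquad
\|K_\lambda^{3d+2}\|\le(n/k)^{-k/16}.
\]
Counting tableaux gives
$\Delta_\lambda\le\binom nk\Delta_\mu\le(n/k)^{2k}\Delta_\mu$. So a product of
boundedly many copies of these two operators has norm at most
$1/\Delta_\lambda$.
\end{proof}

\section{Proof of main result}\label{proofs}
\begin{proof}[Proof of Theorem \ref{main}]
First let $n$ be large. Fourier inversion, as in \cite{ds}, and Lemmas
\ref{shapes} and \ref{contract} give
\[
\bigl|n!\,\P(\pi_t=g)-1\bigr|\le\sum_\lambda\Delta_\lambda^2\|K_\lambda^t\|
\le\sum_\lambda\Delta_\lambda^{2-\lfloor t/t_1\rfloor},
\]
where $\lambda\ne(n)$ runs over the partitions with at most $n/2$ rows. At most
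$2^k$ partitions have level $k$, so Lemma \ref{shapes} gives
$\sum_\lambda\Delta_\lambda^{-6}\le1$. Each of these representations has
dimension at least $n-1$. For $t\ge18t_1$, the sum is therefore at most
$(n-1)^{8-\lfloor t/t_1\rfloor}\le2^{-ct}$.

The finitely many remaining $n$ are absorbed into the constants, once we know
that $\pi_t$ has full support for some $t$. The law of $\pi_1$ is uniform on a
coset $g_0\Gamma$, where $\Gamma$ is generated by the transpositions of the
switches. Let $\Gamma'$ be generated by the groups $g_0^{-i}\Gamma g_0^i$. Then
$\pi_t\in g_0^t\Gamma'$. A card can reach any position in $d+1$ steps, so
$\Gamma'$ is transitive. Being generated by transpositions, it equals $\Sym_n$.
If $t$ is the order of $g_0$, the support of $\pi_t$ contains every group
$g_0^{-i}\Gamma g_0^i$. So the support is full at some multiple of that time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
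Let $i=d-1-\lceil\log d\rceil\ge1$ and $t=2d-1+i$. At any time $s\ge d$, the
binary digits of the position of a card are its last $d$ bits
$u_{s-d+1},\dots,u_s$. Color red the cards that start at even positions. Let
$A$ be the event that at time $t$ they occupy the positions below $n/2$.
Equivalently, $u_{d+i}=0$ for every red card.

At step $d$ each switch holds exactly one red card. So at time $d$ the red set
is uniform among the $2^{n/2}$ sets that contain one point from each edge of the
matching $\mathcal M=\{\{2x,2x+1\}\}$. Condition on the coins of steps
$d+1,\dots,d+i-1$. The switches of step $d+i$ then pull back to a perfect
matching $\mathcal M'$ of the positions at time $d$.

Both matchings preserve the digits $u_{i+1},\dots,u_{d-1}$. So
$\mathcal M\cup\mathcal M'$ has at least $2^{d-1-i}\ge d$ components, and each
has two proper two-colorings. Hence, with probability at least $2^{d-n/2}$, every
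switch of step $d+i$ holds exactly one red card. Given this, $A$ has
probability $2^{-n/2}$. Thus $\P(A)\ge n2^{-n}$.

Under the uniform law, $A$ has probability
$\binom n{n/2}^{-1}\le\sqrt{2n}\,2^{-n}$. The ratio is at least
$\sqrt{n/2}>5/4$. The uniform distance is nonincreasing in time, so $\tmix>t$.
\end{proof}

\section{Appendix A}
We return to the setting of Section \ref{tagged}. Put $R=1003r$. In this
appendix we show that the position of the tagged card is nearly uniform, apart
from about $R$ bits.

\begin{lemma}\label{coarse}
Let $s$ be a multiple of $r$ with $110mr\le s\le t_0$. Let $V$ be obtained from
$X_s$ by $R$ steps with independent fair bits. Then
\[
H(X_s\mid\cG_s)\ge\log n-Cr-C\kappa
\qquad\text{and}\qquad I(X_0;V\mid\cE_s)\le C\kappa+\eta.
\]
\end{lemma}

Throughout this appendix we fix $s$ and alter the process after time $s$. For
$i>s$, let $u_i$ be an independent fair bit and put $\cE_i=\cE_s$. These steps
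count as free, with $\Lambda_i=\sigma_i=\kappa_i=0$. The number $\kappa$ keeps
its original value. Then $V=X_{s+R}$, and (\ref{leak})--(\ref{tail}) and Lemma
\ref{onestep} remain valid.

\smallskip\noindent{\bf Digits.} In place of the coordinates of the hypercube
we use the digits of a randomly shifted real number. Let $B=2^r$ and
$\gamma=B^{m-1}/n$, so that $B^{-2}<\gamma\le B^{-1}$. Define
\[
z_i=\zeta+\gamma\Bigl(X_0+\sum_{l\le i}u_l2^{-l}\Bigr),\qquad
W(b,\ell)=\lfloor B^bz_{br}\rfloor\bmod B^\ell.
\]
Thus the \emph{window} $W(b,\ell)$ consists of the base $B$ digits
$b-\ell+1,\dots,b$ of $z_{br}$. Its deficit is measured against $B^\ell$ values.
We have
\begin{align}
&0\le z_{i'}-z_i<\gamma2^{-i}&&\text{for }i\le i',\label{settle}\\
&B^az_i\equiv B^a\zeta+2^{(a+m-1)r-i}X_i/n\pmod1
&&\text{for }i\le(a+m-1)r.\label{read}
\end{align}
Since $\zeta$ is uniform and independent of the path, (\ref{settle}) shows that
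carries are rare: the first $\ell$ digits of $W(b,\ell+1)$ agree with
$W(b-1,\ell)$ except with probability at most $1/B$. By Fano's inequality,
changing a variable with at most $n^C$ values on an event of probability $C/B$
changes any deficit in which it appears by at most $\eta$.

\begin{lemma}\label{digit}
Let $b\ge4$ and $0\le\ell\le2m$. Let $G\in\cH_{(b-4)r}$ and
$G'\in\cH_{(b-1)r}$, with $G'\subset G$. Suppose that for $(b-4)r\le i<br$ there
are events $F_i$ such that
\[
\P(G\cap F_i,\,X_i=x\mid\cG_i)\le B^{-\ell-7}\quad\text{for all }x.
\]
Put $\beta=\sum_i(\kappa_{i+1}+\P(G\setminus F_i))$, summing over the same $i$.
Then
\[
\df_{G'}\bigl(W(b,\ell+1)\mid\cG_{br}\bigr)\le
\df_{G'}\bigl(W(b-1,\ell)\mid\cG_{(b-1)r}\bigr)
+C\beta+r\,\P(G\setminus G')+\eta.
\]
If $(b-4)r\ge s$, this holds with $\beta=0$, and no events $F_i$ are needed.
\end{lemma}
\begin{proof}
Let $Z=\lfloor B^{b+1}z_{(b-4)r}\rfloor\bmod B^{\ell+2}$. Let $U<B^4$ be the
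integer with binary digits $u_{(b-4)r+1},\dots,u_{br}$. Together, $Z$ and any
initial segment of these bits take at most $B^{\ell+6}$ values. Reveal the bits
in order, using (\ref{leak}) to enlarge the $\sigma$-field and Lemma
\ref{onestep} for each new bit. This gives
\[
\df_G(U\mid Z,\cG_{br})\le C\beta+\eta.
\]
The left side is zero if $(b-4)r\ge s$.

Put $Y=\lfloor Z/B+\gamma U\rfloor$. Then $Y\bmod B^{\ell+1}=W(b,\ell+1)$ unless
the fractional part of $B^bz_{br}$ is less than $1/B$, which has probability
$1/B$. Given $Z$, the integer $\lfloor Y/B\rfloor$ takes at most $\gamma B^3+2$
values. Given $Z$ and $Y$, the integer $U$ takes at most $1/\gamma+1$ values. The
product of these two counts is at most $B^3(1+C/B)$. So, under
$\P(\cdot\mid G)$,
\[
H(U\mid Z,\cG_{br})\le3r+\eta+
H\bigl(Y\bmod B\bigm|\lfloor Y/B\rfloor,Z,\cG_{br}\bigr).
\]
By Fano's inequality, it follows that the newest digit satisfies
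\[
\df_G\bigl(W(b,1)\mid W(b-1,\ell),\cG_{br}\bigr)\le C\beta+\eta.
\]
By (\ref{shrink}), replacing $G$ by $G'$ here costs at most
$H(\one_{G\setminus G'})\le r\,\P(G\setminus G')+2/B$. By (\ref{leak}), passing
from $\cG_{(b-1)r}$ to $\cG_{br}$ raises the deficit of $W(b-1,\ell)$ on $G'$ by
at most $\beta$. The chain rule and one more use of Fano's inequality finish the
proof.
\end{proof}

\smallskip\noindent{\bf A slowly growing window.} Lemma \ref{digit} needs the
position to be spread out, and we shall deduce this from the spread of an
earlier window. To keep errors from compounding, we discard an outcome as soon
as its window is too likely. Discarding it lowers the deficit, and this limits
how much can be discarded.

Let $b_*=s/r+4$. For $0\le b\le b_*$, put
\[
j_b=1000+\Bigl\lceil\frac{b_*-b}{100}\Bigr\rceil,\qquad
\ell_b=\max(m-j_b,0),\qquad W_b=W(b,\ell_b).
\]
Note that $\ell_b\ge1$ implies $b>10m$. Let $G_0$ be the whole space, and define
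\[
G_b=G_{b-1}\cap\bigl\{\P(W_b\mid\cG_{br},G_{b-1})\le B^{j_b/100-\ell_b}\bigr\},
\qquad p_b=\P(G_{b-1}\setminus G_b).
\]
Then $G_b\in\cH_{br}$.

\begin{lemma}\label{spread}
For $b\le b_*$ with $\ell_b\ge1$ and for $(b-4)r\le i<br$, there are events
$F_{b,i}$ such that
\[
\P(G_{b-4}\cap F_{b,i},\,X_i=x\mid\cG_i)\le B^{-\ell_b-7}\quad\text{for all }x,
\qquad\text{and}\qquad\sum_{b,i}\P(F_{b,i}^c)\le C\kappa+\eta.
\]
\end{lemma}
\begin{proof}
Write $j=j_b<m$ and $a=b-j+1$. Then $j\le j_a\le1.02j$ and
$\ell_a\ge\ell_b-0.02j$. Consider the steps $ar+1,\dots,i$. There are at least
$(j-5)r$ and at most $d$ of them. Let $F_{b,i}$ be the event that at least a
quarter of them are free and that the sum of their $\Lambda_l$ is at most
$jr/100$.

By (\ref{bayes}), on $F_{b,i}$ the conditional probability of the tagged path
is multiplied by at most $B^{j/100-(j-5)/4}$ between times $ar$ and $i$. By
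(P1), a path up to time $ar$ has at most one continuation with $X_i=x$.

Given $\zeta$, the paths with $X_i=x$ have at most two possible values of $W_a$.
This is clear if $\ell_a=0$. Otherwise $i\le(a-\ell_a+m-1)r$, so (\ref{read})
determines $B^{a-\ell_a}z_i$ modulo $1$. By (\ref{settle}), this number is within
$B^{-\ell_a}$ of $B^{a-\ell_a}z_{ar}$, which leaves two values.

On $G_a$, each value of $W_a$ has mass at most $B^{j_a/100-\ell_a}$ given
$\cG_{ar}$. Since $G_{b-4}\subset G_a$, the probability in the lemma is at most
\[
2B^{j/100-(j-5)/4}B^{j_a/100-\ell_a}\le B^{-\ell_b-j/5+3}\le B^{-\ell_b-7}.
\]

It remains to bound $\P(F_{b,i}^c)$. Condition on the coins and on the identity
of the tagged card. By (P2), the cards it meets during these steps are
distinct. The exposed cards form a uniform $k$-subset of the other $N-1$ cards of
$S$, and $k\le0.7(N-1)$. By Hoeffding's inequality for sampling without
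replacement \cite{hoe}, more than three quarters of the steps are forced with
probability at most $2^{-cjr}$. Together with (\ref{tail}), this gives
\[
\P(F_{b,i}^c)\le\eta+\frac C{j_br}\sum_{(b-j_b+1)r<l\le br}\sigma_l.
\]
Fix $l$ and put $a'=\lceil l/r\rceil$. The term $\sigma_l$ appears for at most
$j_{a'}$ values of $b$, and each of them has $j_b\ge j_{a'}/2$. For each $b$ there
are $4r$ values of $i$. So the total coefficient of $\sigma_l$ is at most $C$.
\end{proof}

\begin{lemma}\label{killed}
We have $\sum_{b\le b_*}rj_bp_b\le C\kappa+\eta$.
\end{lemma}
\begin{proof}
Let $\Phi_b=\df_{G_b}(W_b\mid\cG_{br})$. If $\ell_b=0$ then $\Phi_b=p_b=0$, so
suppose that $\ell_b\ge1$. Split the expectation defining
$\df_{G_{b-1}}(W_b\mid\cG_{br})$ into two parts. On $G_{b-1}\setminus G_b$ the
integrand exceeds $rj_b/100$. The part on $G_b$ equals
\[
\Phi_b+\E\bigl[\one_{G_b}\log\P(G_b\mid\cG_{br},G_{b-1})\bigr]\ge\Phi_b-2p_b,
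\]
because $y\log y\ge-2(1-y)$ on $[0,1]$. Therefore
\[
\Phi_b+(rj_b/100-2)p_b\le\df_{G_{b-1}}(W_b\mid\cG_{br}).
\]

Apply Lemma \ref{digit} with $\ell=\ell_b-1$, $G=G_{b-4}$, $G'=G_{b-1}$ and
$F_i=F_{b,i}$. Since $\ell\le\ell_{b-1}$, the window $W(b-1,\ell)$ is part of
$W_{b-1}$, so its deficit is at most $\Phi_{b-1}$. We obtain
\[
\Phi_b+(rj_b/100-2)p_b\le\Phi_{b-1}+C\beta_b+r(p_{b-3}+p_{b-2}+p_{b-1})+\eta,
\]
where $\sum_b\beta_b\le C\kappa+\eta$ by Lemma \ref{spread}. Now sum over $b$, and
use $\Phi_{b_*}\ge0$ and $rj_b/100-2-3r\ge rj_b/200$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{coarse}]
Let $a=b_*-m+1000$. We grow the window $W(b,b-a)$ one digit at a time, starting
from $b=a$. At each stage we apply Lemma \ref{digit} with $G$ and $G'$ equal to
the whole space.

For $a<b\le b_*$ we have $b-a\le\ell_b$. So by Lemma \ref{spread} we may take
$F_i=G_{b-4}\cap F_{b,i}$. By Lemma \ref{killed}, the total error due to the
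events $G_{b-4}$ is at most a constant times
\[
\sum_{b\le b_*}4r\,\P(G_{b-4}^c)\le4r\sum_b(b_*-b)p_b\le400\sum_brj_bp_b
\le C\kappa+\eta.
\]
For $b>b_*$ we have $(b-4)r\ge s$, so each digit costs only $\eta$. Hence
\begin{equation}\label{window}
\df\bigl(W(b,b-a)\mid\cG_{br}\bigr)\le C\kappa+\eta
\qquad\text{for }a\le b\le a+m+2.
\end{equation}

First take $b=s/r$. This window has $m-1004$ digits, and by (\ref{read}) it is a
function of $\zeta$ and $X_s$. Since $\log n<(m+1)r$, the first assertion
follows.

Next take $b=a+m+2$, and call this window $W$. Since $s+R=(a+m-1)r$, equation
(\ref{read}) gives
\[
B^az_{br}\equiv B^a\zeta+(V+\theta)/n\pmod1,
\]
where $\theta$ is uniform on the multiples of $B^{-3}$ in $[0,1)$. The window $W$
determines the left side modulo $1$ to within $B^{-m-2}<1/(Bn)$. So $W$ and
$\zeta$ determine $V$, except with probability at most $2/B$. Since
$\cG_{br}=\cG_s$, Fano's inequality and (\ref{window}) give
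\[
I(X_0;V\mid\cE_s)\le I(X_0;W\mid\cE_s)+\eta\le\df(W\mid\cG_s)+\eta
\le C\kappa+\eta.\qedhere
\]
\end{proof}

\section{Appendix B}
We now deal with the remaining $R$ bits and prove Lemma \ref{key}. We use the
unaltered process of Section \ref{tagged}. The principle that a meeting of two
cards destroys information unless their conditional laws are already close is
the one behind Morris's entropy method \cite{m4,m3}.

We need Shearer's inequality \cite{shearer} in the following form. Suppose that
a random set of indices is independent of a random bit string and contains each
index with probability $\theta$. Then the mean relative entropy of the selected
bits, with respect to fair bits, is at most $\theta$ times that of the whole
string.

\begin{lemma}\label{fine}
If $S$ is the whole deck, then
$H(X_{t_0}\mid\cG_{t_0})\ge\log(n-k)-C\kappa-\eta$.
\end{lemma}
\begin{proof}
Call a position \emph{open} at a given time if it holds no exposed card. Given
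$\cE_i$, the position $X_i$ is uniform on the $n-k$ open positions. So our task
is to bound $I_{t_0}$, where
\[
I_i=\log(n-k)-H(X_i\mid\cG_i)=I(X_0;X_i\mid\cE_i)=I(X_0;X_i,\cE_i\mid\cE_0).
\]
For $i\ge s$, let $\cF_i=\cE_i\vee\sigma(X_s,\dots,X_i)$. Under $\tilde\P_i$, the
law of $(\xi_i,u_i)$ given $\cH_{i-1}$ depends only on $\cE_{i-1}$ and $X_{i-1}$.
Hence
\begin{equation}\label{markov}
I(X_0;\cF_i\mid\cF_{i-1})\le\sigma_i\qquad(i>s).
\end{equation}
Taking $s=i-1$ shows that $I_i\le I_{i-1}+\sigma_i$.

Now let $s$ and $V$ be as in Lemma \ref{coarse}, with $s+R+r\le t_0$. Put
\[
s'=s+R+1,\qquad\kappa'=\sum_{s<i\le s'}\kappa_i,\qquad
\delta=I_s-I_{s'}+2\kappa'.
\]
Then $\delta\ge\kappa'$. We claim that
\begin{equation}\label{dissipate}
I(X_0;X_s\mid V,\cE_s)\le CR\delta+\eta.
\end{equation}

\smallskip\noindent{\bf Step 1: cards that meet have similar laws.} For open
$x$, let $f_x$ be the law of $X_0$ given $\cE_s$ and $X_s=x$. Define $f'_y$ in
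the same way at time $s'$. By (\ref{markov}) and the chain rule, both
$I(X_0;\cF_{s'}\mid\cE_s,X_s)$ and $I(X_0;\cF_{s'}\mid\cE_{s'},X_{s'})$ are at
most $\delta$. Comparing $f_{X_s}$ and $f'_{X_{s'}}$ with the law of $X_0$ given
$\cF_{s'}$ gives
\[
\E\He(f_{X_s},f'_{X_{s'}})\le4\delta.
\]
Let $X^*$ be the other output of the tagged card's switch at step $s'$. Under
$\tilde\P_{s'}$, the two outputs are equally likely when the step is free. Using
(\ref{change}) once in each direction, we get
\[
\E\bigl[\one\{\text{step $s'$ is free}\}\He(f_{X_s},f'_{X^*})\bigr]\le C\delta.
\]

Let $v$ be an independent uniform position, and put $v'=v+n/2\bmod n$. Let $x$
and $x'$ be the positions at time $s$ of the cards that are at $v$ and $v'$ at
time $s+R$. These cards meet at step $s'$. Suppose that both are unexposed, and
let $y$ be the position of the first at time $s'$. Then
\[
\He(f_x,f_{x'})\le2\He(f_x,f'_y)+2\He(f_{x'},f'_y).
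\]
The tagged card is a uniform unexposed card, independent of the coins. So the
two preceding expectation bounds control the two terms, and
\begin{equation}\label{pair}
\E\bigl[\one\{x,x'\text{ open}\}\He(f_x,f_{x'})\bigr]\le C\delta.
\end{equation}

\smallskip\noindent{\bf Step 2: the cards that meet are nearly a random pair.}
Let $A(v)$ be the set of positions from which $v$ can be reached in $R$ steps. By
(P1) it has $2^R$ elements. Trace the two cards backward from $v$ and $v'$. By
(P2), this reads two distinct coins at each of the steps $s+R,\dots,s+1$. If the
coins read were fair and independent, $(x,x')$ would be uniform on
$A(v)\times A(v')$.

Let $D'_i$ be the mean relative entropy of the coins of step $i$, given those of
steps $1,\dots,s$ and $i+1,\dots,s+R$. Given these coins, each switch of step $i$
is read with probability $4/n$ over the choice of $v$. By Shearer's inequality,
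convexity and the chain rule, the mean relative entropy of all the coins read,
given $v$ and $\cE_s$, is at most
\[
\frac4n\sum_{s<i\le s+R}D'_i=\frac4n\sum_{s<i\le s+R}D_i\le4\kappa'.
\]
By (\ref{change}), inequality (\ref{pair}) remains true, with a larger constant,
when $(x,x')$ is chosen uniformly from $A(v)\times A(v')$.

\smallskip\noindent{\bf Step 3: averaging.} Let $\bar f_v$ be the average of
$f_x$ over the open $x\in A(v)$, or any fixed law if there are none. By
Hoeffding's inequality, at least a quarter of $A(v')$ is open, except with
probability $\eta$. Given $\cE_s$, the pair $(X_s,V)$ has the law of $(x,v)$
conditioned on $x$ being open, an event of probability at least $0.3$. So by
convexity,
\[
\E\He(f_{X_s},\bar f_{V+n/2})\le C\delta+\eta.
\]
By convexity again, the same bound holds for $\E\He(\bar f_V,\bar f_{V+n/2})$. The
triangle inequality then gives $\E\He(f_{X_s},\bar f_V)\le C\delta+\eta$. Now
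$\bar f_V$ is the law of $X_0$ given $V$ and $\cE_s$, and
$f_{X_s}\le2^R\bar f_V$. Thus (\ref{reverse}) yields (\ref{dissipate}).

\smallskip\noindent{\bf Step 4: iteration.} By (\ref{dissipate}) and Lemma
\ref{coarse}, $I_s\le\theta+L\delta$, where $\theta=C\kappa+\eta$ and $L=CR$ do not
depend on $s$. Put $s''=s+R+r$. Using $I_i\le I_{i-1}+\sigma_i$ between times
$s'$ and $s''$, we find
\[
I_{s''}-\theta\le\Bigl(1-\frac1L\Bigr)(I_s-\theta)+2\sum_{s<i\le s''}\kappa_i.
\]
Apply this to $\lfloor90m/1004\rfloor$ consecutive intervals of length $R+r$, the
last of which ends at $t_0$. Since $I_s\le\log n$ and $m/L\ge c\sqrt d$,
\[
I_{t_0}\le\theta+2\kappa+e^{-c\sqrt d}\log n\le C\kappa+\eta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
Let $T$ consist of the first $h$ cards in the random order of $S$. Every $k<h$
satisfies $k\le(2N-1)/3\le0.7(N-1)$, since $N\ge11$. Reveal the final positions
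of the cards of $T$ in order. Conditioning on the whole paths of the earlier
cards can only lower the entropy. So the average of $H(\pi_{t_0}|_T)$ is at least
\[
\sum_{k<h}H(X_{t_0}\mid\cG_{t_0}),
\]
where the $k$th term has $k$ exposed cards. Lemma \ref{coarse} with $s=t_0$ and
inequality (\ref{budget}) give (\ref{keya}). Lemma \ref{fine} and (\ref{budget})
give (\ref{keyb}).
\end{proof}

\end{document}
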